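\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}

\title{\bf Current fluctuations of the open non-compact spin chain:\\ duality, additivity principle and universal correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the boundary-driven particle and energy processes that Frassek, Giardin\`a and Kurchan obtained from the integrable $\mathfrak{sl}(2)$ Heisenberg chain. Their duality, which describes the configuration, is extended to the joint law of the configuration and the time-integrated current. The dual evolution is self-adjoint and commutes with an explicit positive integral operator.

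For every spin $s>0$, every length and all reservoir parameters, this gives a large deviation principle for the current and an exact representation of its cumulant generating function. For long chains we prove the formula predicted by the additivity principle of Bodineau and Derrida, for all values of the current. We also prove the universal finite-size correction predicted by Imparato, Lecomte and van Wijland. Hydrodynamic large deviations, which are not available for these models, are not used.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The setting}

A diffusive system placed between two reservoirs carries a fluctuating current. Let $Q(t)$ be the net amount of mass received from the left reservoir up to time $t$. Its long-time statistics are encoded in
\[
\Lambda(\lambda)=\lim_{t\to\infty}\frac1t\log\E\, e^{\lambda Q(t)} .
\]
In spin chain language, $-\Lambda$ is the ground state energy of a Hamiltonian with one twisted boundary term. The twisted Hamiltonian is not stochastic, and the steady state does not determine $\Lambda$.

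For a system of length $L$ with constant diffusivity $\mathsf D$ and quadratic mobility $\sigma$, fluctuating hydrodynamics predicts
\begin{equation}\label{prediction}
\Lambda(\lambda)\simeq\frac{\Lambda_0(\lambda)}{L}+\frac{\mathsf D}{8L^2}\,\cF\Big(\frac{\sigma''}{2\mathsf D^2}\Lambda_0(\lambda)\Big),
\end{equation}
up to a model-dependent shift of $L$. The leading term $\Lambda_0$ is given by the additivity principle of Bodineau and Derrida \cite{BD}; see also \cite{DDR}. The second term was found by Imparato, Lecomte and van Wijland \cite{ILW}. It contains the universal function
\begin{equation}\label{F}
\cF(u)=4\sum_{k\ge1}\Big(\pi^2k^2-u-\pi k\sqrt{\pi^2k^2-2u}\Big),\qquad u<\frac{\pi^2}{2},
\end{equation}
which first appeared for systems on a ring \cite{ADLW}.

Both terms rest on the assumption that an atypical current is produced by a time-independent density profile. For convex mobility, as in the Kipnis--Marchioro--Presutti (KMP) model \cite{KMP}, this assumption fails on a ring \cite{BDGJL}. With reservoirs it is supported by simulations \cite{HG}. There is also a more basic difficulty. The invariant measures of such models have only exponential tails, and the hydrodynamic large deviation principle behind \eqref{prediction} has not been proved; see the discussions in \cite{CFFGR,GS1}. Here we derive both terms of \eqref{prediction} from the microscopic dynamics, for the integrable models of this class.

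\subsection{Models and relation to previous literature}

The models, now called harmonic processes, were introduced by Frassek, Giardin\`a and Kurchan \cite{FGK}. These authors found integrable reservoirs and proved, for spin $\frac12$, a duality that expresses stationary correlations through absorption probabilities. The energy version for general spin is studied in \cite{FFG}.

The steady state is by now well understood. Frassek and Giardin\`a \cite{FG} computed all its factorial moments. It was identified as a mixture of product measures in \cite{CFGGT,CFFGR}. The paper \cite{CFFGR} also proves large deviations and an additivity principle for the stationary \emph{density}; see \cite{RvT} for further limit theorems. Giardin\`a, Redig and van Tol \cite{GRvT} showed that the mixing parameters follow a Markov dynamics, the hidden parameter model. A multispecies extension is constructed in \cite{CFG}.

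The closest work on dynamical fluctuations is that of Giardin\`a and Sasamoto \cite{GS1,GS2}. They obtain path-space large deviations on a fixed lattice in the limit $s\to\infty$, and announce a computation of a current generating function in that limit. We keep $s$ finite. To our knowledge, neither term of \eqref{prediction} has been proved before for a boundary-driven model of KMP type. For open exclusion processes, exact results on the current are found in \cite{DDR,GLMV}.

Several of our tools come from earlier work. Our dual process is the hidden parameter model, whose bulk duality and invariant measure are in \cite{GRvT}. The description by walkers in a random environment is the continuous-time form of \cite{BC}. That the reservoirs and $\lambda$ enter through a single variable $\omega$ was discovered for symmetric exclusion in \cite{DDR}, and related to the global symmetry in \cite{LIW}. Replacing a Hamiltonian by a commuting integral operator is the idea behind Baxter's Q-operator \cite{PG,DKM}. The appendix uses the Abel transform of causal kernels on the hyperboloid \cite{FV}.

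\subsection{Informal description of the main results}

\noindent{\bf (i)} The duality of \cite{FGK} extends to the joint law of configuration and current, at all times and for all spins. The reservoirs become a logarithmic potential for the dual process (Section~\ref{sec:duality}).

\medskip
\noindent{\bf (ii)} The dual evolution commutes with a positive integral operator. This yields the full large deviation principle for the current at fixed length. It also yields a formula for $\Lambda$ as an elementary function of $\omega$ plus a non-negative fluctuation term (Section~\ref{sec:kernel}).

\medskip
\noindent{\bf (iii)} For long chains the integral operator converges to a Gaussian kernel on the space of Brownian bridges. Its ground state is explicit, and \eqref{prediction} follows throughout the open interval where $\Lambda_0$ is defined (Section~\ref{sec:limit}). In particular the limiting rate function shows no dynamical phase transition.

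\section{The open chain and its current}

\subsection{Particle and energy processes}

Fix $s>0$, $N\ge1$ and $\rho_a,\rho_b>0$, and write
\[
\alpha=2s,\qquad L=N+1,\qquad \nu(du)=(1-u)^{\alpha-1}\frac{du}{u}\quad(0<u<1).
\]
The chain has sites $1,\dots,N$. The extra sites $0$ and $L$ stand for the reservoirs, and whatever moves there is removed. In both models the configuration is denoted by $M(t)=(M_1(t),\dots,M_N(t))$, and $\E_m$ is the expectation with $M(0)=m$.

In the \emph{particle process}, $k\ge 1$ of the $m_i$ particles at site $i$ move to a given neighbour $j=i\pm1$ at rate
\begin{equation}\label{rates}
\frac1k\,\frac{\Gamma(m_i+1)\Gamma(m_i-k+\alpha)}{\Gamma(m_i-k+1)\Gamma(m_i+\alpha)}
=\binom{m_i}{k}\int_0^1u^k(1-u)^{m_i-k}\,\nu(du).
\end{equation}
The left reservoir injects $k$ particles at site $1$ at rate $\frac1k\big(\frac{\rho_a}{1+\rho_a}\big)^k$. The right reservoir does the same at site $N$, with $\rho_b$.

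In the \emph{energy process}, $m_i\in[0,\infty)$, and a fraction $u$ of $m_i$ moves to $j=i\pm1$ at rate $\nu(du)$. The reservoirs inject an amount $\xi$ at rates $e^{-\xi/\rho_a}d\xi/\xi$ and $e^{-\xi/\rho_b}d\xi/\xi$. For $s=\frac12$ this is the L\'evy process of \cite{FGK}.

The current $Q(t)$ is the amount injected by the left reservoir during $[0,t]$, minus the amount moved to site $0$. We set
\begin{equation}\label{AB}
(A,B)=\begin{cases}\big(\rho_a(e^\lambda-1),\ \rho_b(e^{-\lambda}-1)\big)&\text{for particles},\\[2pt]
(\rho_a\lambda,\ -\rho_b\lambda)&\text{for energy},\end{cases}
\qquad \omega=1-(1-A)(1-B).
\end{equation}
The counting parameter ranges over $\cD=\{\lambda\in\mathbb R:A<1,\ B<1\}$. This is a bounded open interval containing $0$, and $\omega<1$ on it. For $\omega<1$ define
\begin{equation}\label{theta}
\theta=\phi^2,\qquad
\phi=\begin{cases}\arcsin\sqrt\omega,&0\le\omega<1,\\ \mathrm i\operatorname{arsinh}\sqrt{-\omega},&\omega<0.\end{cases}
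\end{equation}
The map $\omega\mapsto\theta$ is an analytic bijection from $(-\infty,1)$ to $(-\infty,\pi^2/4)$. All functions of $\phi$ below are even, and are extended to $\phi=0$ by continuity.

\subsection{Statistics of the current}

Let $\Sigma=\{x:0=x_0\le x_1\le\dots\le x_N\le x_L=1\}$ and $\Delta_i=x_{i+1}-x_i$. Let $\pi_\alpha$ be the ordered Dirichlet law on $\Sigma$, with density proportional to $\prod_{i=0}^N\Delta_i^{\alpha-1}$. Its mean is the point $\bar x$ with $\bar x_i=i/L$. Put
\begin{equation}\label{CJ}
C(x,x')=\prod_{i=1}^N\big[\cos\phi(x_i-x_i')\big]^{-\alpha},\qquad
J(x)=\prod_{i=0}^N\Big(\frac{\sin\phi\Delta_i}{\phi\Delta_i}\Big)^{\alpha-1},
\end{equation}
and let $T$ be the operator on $L^2(\pi_\alpha)$ with kernel
\[
T(x,x')=\sqrt{J(x)}\,C(x,x')\sqrt{J(x')}.
\]

We will use the theorem of Jentzsch: a Hilbert--Schmidt operator with a symmetric, strictly positive kernel has a simple largest eigenvalue, with a strictly positive eigenfunction. We call this eigenfunction, normalised in $L^2$, the \emph{Perron function}. By orthogonality, every non-negative eigenfunction is a multiple of it.

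Let $\Psi$ be the Perron function of $T$. Define
\begin{equation}\label{R}
R(x)=-\sum_{i=1}^N\log\Big(1-\tan^2\frac{\phi}{L}\,\tan^2\phi(x_i-\bar x_i)\Big),\qquad
\langle R\rangle=\frac{\int R(x)\Psi(x)T(x,\bar x)\,\pi_\alpha(dx)}{\int\Psi(x)T(x,\bar x)\,\pi_\alpha(dx)},
\end{equation}
and
\begin{equation}\label{exact}
\mu_N(\omega)=-2L\log\cos\frac\phi L+\langle R\rangle .
\end{equation}
We will see that $R$ is finite and non-negative, so the first term is a lower bound for $\mu_N$. The function $\mu_N$ depends on the model only through $s$ and $N$.

\begin{theorem}\label{main}
Let $s>0$ and $\rho_a,\rho_b>0$. The following holds for the particle process and for the energy process, from any initial configuration $m$.
\begin{enumerate}
\item[(a)] For every $N\ge1$ and $\lambda\in\cD$,
\[
\sup_{t\ge0}\Big|\log\E_m\big[e^{\lambda Q(t)}\big]-t\,\mu_N(\omega(\lambda))\Big|<\infty .
\]
\item[(b)] For every $N\ge 1$, the function $\mu_N$ is real analytic on $(-\infty,1)$. As $t\to\infty$, the variable $Q(t)/t$ satisfies the large deviation principle on $\mathbb R$ with speed $t$ and rate function
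\[
I_N(j)=\sup_{\lambda\in\cD}\{\lambda j-\mu_N(\omega(\lambda))\}.
\]
\item[(c)] As $N\to\infty$, uniformly for $\omega$ in compact subsets of $(-\infty,1)$,
\begin{equation}\label{expansion}
\mu_N(\omega)=\frac{\theta}{N+1}+\frac{\cF(2\theta)}{16s\,(N+1)^2}+o(N^{-2}),\qquad\theta=\big(\arcsin\sqrt\omega\,\big)^2 .
\end{equation}
\end{enumerate}
\end{theorem}

The models have $\mathsf D=1/\alpha$. At density $\alpha\rho$ their mobility is $2\rho(1+\rho)$ for particles and $2\rho^2$ for energy. Hence $\sigma''/2\mathsf D^2=2$, and \eqref{expansion} is exactly \eqref{prediction} with $L=N+1$.

\begin{corollary}\label{cor}
For each $j\in\mathbb R$, the supremum $I(j)=\sup_{\lambda\in\cD}\{\lambda j-\theta(\omega(\lambda))\}$ is attained at a unique point $\lambda_j$, and
\begin{equation}\label{rate}
L\,I_N(j/L)=I(j)-\frac{\cF\big(2\theta(\omega(\lambda_j))\big)}{16sL}+o(L^{-1}).
\end{equation}
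Moreover, \eqref{expansion} may be differentiated any number of times at $\omega=0$. It thus gives the first two orders in $1/L$ of every scaled cumulant $\partial_\lambda^r\mu_N(\omega(\lambda))|_{\lambda=0}$.
\end{corollary}

\section{Duality}\label{sec:duality}

\subsection{Duality function}

The dual process $Z(t)$ has $N$ real components and fixed boundary values $z_0,z_L$. Its generator is
\begin{equation}\label{G}
\cG h(z)=\sum_{i=1}^N\sum_{j=i\pm1}\int_0^1\big[h(z^{i,j,u})-h(z)\big]\,\nu(du),
\end{equation}
where $z^{i,j,u}$ is obtained from $z$ by replacing $z_i$ with $(1-u)z_i+uz_j$. We write $\widetilde\E_z$ for its expectation. We take $z_L=1$ and
\[
\begin{array}{llll}
d(\xi,z)=z^\xi,&z_0=e^{-\lambda},&\hat\rho=\rho_ae^\lambda&\text{for particles},\\[2pt]
d(\xi,z)=e^{\xi(z-1)},&z_0=1-\lambda,&\hat\rho=\rho_a&\text{for energy}.
\end{array}
\]
The duality function and the potential are
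\[
D(m,z)=\prod_{i=1}^Nd(m_i,z_i),\qquad
U(z)=-\log\big(1-\hat\rho\,(z_1-z_0)\big)-\log\big(1-\rho_b(z_N-1)\big).
\]
Call a real number \emph{admissible} if it is smaller than $\min(z_0+1/\hat\rho,\,1+1/\rho_b)$ and, for particles, non-negative. For $\lambda\in\cD$ both $z_0$ and $z_L$ are admissible. The dual dynamics only takes convex combinations, so it preserves admissibility.

\begin{theorem}\label{duality}
For $\lambda\in\cD$, admissible $z_1,\dots,z_N$ and $t\ge0$,
\begin{equation}\label{dual}
\E_m\Big[e^{\lambda Q(t)}D(M(t),z)\Big]=\widetilde\E_z\Big[e^{\int_0^tU(Z(r))\,dr}\,D(m,Z(t))\Big].
\end{equation}
\end{theorem}

The duality of \cite{FGK} corresponds to $\lambda=0$. For particles, the coefficient of $\prod_i(z_i-1)^{\ell_i}$ on the left is then $\E_m\prod_i\binom{M_i(t)}{\ell_i}$. At $s=\frac12$, the operator $\cG+U$ acts on these coefficients as the absorbing dual of \cite{FGK}, and the absorption weights $\rho_a^k/k$ and $\rho_b^k/k$ are the Taylor coefficients of $U$.

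\subsection{Proof of duality}

For each $i\in\{1,\dots,N\}$ and $j=i\pm1$, take an independent Poisson process of marks $(r,u)$ with intensity $dr\,\nu(du)$. To such a mark attach the stochastic matrix on $\{0,\dots,L\}$ that sends $i$ to $j$ with probability $u$ and otherwise does nothing. Since $\int u\,\nu(du)<\infty$, the values $u$ are almost surely summable over bounded time intervals. Thus the product $P(r,t)$ of the matrices in $(r,t]$, with earlier times on the left, converges absolutely.

Let the injections be independent of the marks. The energy process is obtained by distributing an amount placed at site $i$ at time $r$ according to row $i$ of $P(r,t)$. The particle process is obtained by letting the particles move independently, given the marks, with transition matrices $P(r,t)$. Each particle then jumps finitely often in bounded time, and $k$ out of $m_i$ particles jump together at the rate on the right of \eqref{rates}.

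Fix $t$ and put $Z(\tau)=P(t-\tau,t)z$, with $z=(z_0,\dots,z_L)$ a column vector. The matrix of a mark maps $z$ to $z^{i,j,u}$, and the law of the marks is invariant under time reversal. So $Z$ is a version of the dual process on $[0,t]$.

Let $M_0(t)$ and $M_L(t)$ be the amounts moved to the extra sites, and let $Q^+(t)$ be the amount injected on the left. By the choice of $z_0$ and $z_L$,
\[
e^{\lambda Q(t)}D(M(t),z)=e^{\lambda Q^+(t)}\prod_{i=0}^Ld(M_i(t),z_i).
\]
Given the marks and the injections $(r,\xi)$, the expectation of this variable is
\[
D(m,Z(t))\prod_{\text{left injections}}e^{\lambda\xi}\,d\big(\xi,Z_1(t-r)\big)\prod_{\text{right injections}}d\big(\xi,Z_N(t-r)\big).
\]
We average over the injections with the exponential formula for Poisson processes. The required sum and integral are
\[
\sum_{k\ge1}\frac1k\Big(\frac{\rho}{1+\rho}\Big)^k(v^k-1)=-\log\big(1-\rho(v-1)\big),\qquad
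\int_0^\infty e^{-\xi/\rho}(e^{\xi v}-1)\frac{d\xi}\xi=-\log(1-\rho v),
\]
and they converge by admissibility. The result is $D(m,Z(t))\exp\int_0^tU(Z(r))\,dr$. Averaging over the marks gives \eqref{dual}. \qed

\subsection{Reversibility of the ordered dual process}

Write $Z_i=z_0+(1-z_0)Y_i$, where $Y$ has generator \eqref{G} with boundary values $y_0=0$ and $y_L=1$. The process $Y$ preserves $\Sigma$. By \eqref{AB}, the potential becomes
\begin{equation}\label{V}
V(y)=-\log(1-Ay_1)-\log\big(1-B(1-y_N)\big).
\end{equation}
We apply Theorem~\ref{duality} with $z_1=\dots=z_N=1$, which corresponds to $\mathbf 1=(1,\dots,1)\in\Sigma$. The factor $D(m,Z(t))$ stays between two positive constants, so
\begin{equation}\label{FK}
\sup_{t\ge0}\Big|\log\E_m\big[e^{\lambda Q(t)}\big]-\log\widetilde\E_{\mathbf 1}\big[e^{\int_0^tV(Y(r))\,dr}\big]\Big|<\infty .
\end{equation}

The process $Y$ is reversible for $\pi_\alpha$. Indeed, fix all coordinates except the $i$th, and let $y_{i-1}<v<v'<y_{i+1}$. The jumps $v\to v'$ and $v'\to v$ have rate densities
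\[
\frac1{v'-v}\Big(\frac{y_{i+1}-v'}{y_{i+1}-v}\Big)^{\alpha-1}\qquad\text{and}\qquad
\frac1{v'-v}\Big(\frac{v-y_{i-1}}{v'-y_{i-1}}\Big)^{\alpha-1}.
\]
These are in detailed balance with the weight $(v-y_{i-1})^{\alpha-1}(y_{i+1}-v)^{\alpha-1}$. For $h\in C^1(\Sigma)$ the integrals in \eqref{G} converge absolutely and uniformly. Therefore
\[
H=\cG+V
\]
is a bounded map from $C^1(\Sigma)$ to $C(\Sigma)$, and it is symmetric on $C^1(\Sigma)$ for the scalar product $(\cdot,\cdot)$ of $L^2(\pi_\alpha)$.

\section{A commuting integral operator}\label{sec:kernel}

In this section $A,B<1$ are arbitrary, $V$ is given by \eqref{V}, and $\omega=1-(1-A)(1-B)$.

\subsection{Construction of the kernel}

Consider
\begin{equation}\label{k}
k(y,w)=1+\frac{A}{1-A}(1-y)(1-w)+\frac{B}{1-B}\,yw .
\end{equation}
This function is symmetric and affine in each variable. It is positive at the corners of $[0,1]^2$, hence on the whole square. Let $\cK$ be the operator on $L^2(\pi_\alpha)$ with kernel
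\[
K(y,w)=\prod_{i=1}^Nk(y_i,w_i)^{-\alpha}.
\]

\begin{lemma}\label{commute}
With $H$ acting on the variable $y$, we have $H_yK(y,w)=W(y,w)K(y,w)$ for $y,w\in\Sigma$, where
\begin{equation}\label{W}
W(y,w)=\sum_{i=0}^N\log\frac{k(y_i,w_i)\,k(y_{i+1},w_{i+1})}{k(y_{i+1},w_i)\,k(y_i,w_{i+1})}.
\end{equation}
Consequently $H\cK h=\cK Hh$ for all $h\in C^1(\Sigma)$.
\end{lemma}

\begin{proof}
For $r>0$,
\begin{equation}\label{log}
\int_0^1\big[(1-u+ur)^{-\alpha}-1\big]\,\nu(du)=-\log r .
\end{equation}
Both sides vanish at $r=1$. The derivative of the left side is $-\alpha\int_0^1(1-u)^{\alpha-1}(1-u+ur)^{-\alpha-1}du$, which equals $-1/r$ by the substitution $v=(1-u)/(1-u+ur)$.

Since $k(\cdot,w_i)$ is affine, \eqref{log} shows that the term $(i,j)$ of $\cG$ multiplies $K$ by
\[
\log\frac{k(y_i,w_i)}{k(y_j,w_i)}.
\]
Next, $k(y,0)=(1-Ay)/(1-A)$ and $k(y,1)=(1-B(1-y))/(1-B)$. So the two terms of $V$ are given by the same expression, with $(i,j)=(0,1)$ and $(i,j)=(L,N)$. Summing over all ordered pairs of neighbours gives \eqref{W}.

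Both $K$ and $W$ are symmetric in $(y,w)$, hence $H_yK=H_wK$. We multiply by $h(w)$, integrate against $\pi_\alpha(dw)$ and use the symmetry of $H$.
\end{proof}

Let $f$ be the Perron function of $\cK$. It is a multiple of $\cK f$, so it is smooth and strictly positive on the compact set $\Sigma$. By Lemma~\ref{commute}, $Hf$ lies in the same one-dimensional eigenspace of $\cK$. Thus
\[
Hf=\mu f
\]
for a real number $\mu=\mu(A,B)$, and by continuity this holds at every point of $\Sigma$. The Feynman--Kac formula gives $\widetilde\E_y\big[e^{\int_0^tV(Y(r))dr}f(Y(t))\big]=e^{\mu t}f(y)$. Since $f$ lies between two positive constants,
\begin{equation}\label{growth}
\sup_{t\ge0,\ y\in\Sigma}\Big|\log\widetilde\E_y\big[e^{\int_0^tV(Y(r))\,dr}\big]-\mu t\Big|<\infty .
\end{equation}
We now pair the equation $Hf=\mu f$ with the constant function and with $K(\cdot,w)$. By symmetry of $H$, for every $w\in\Sigma$,
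\begin{equation}\label{two}
\mu=\frac{(f,V)}{(f,1)}=\frac{\big(f,\,W(\cdot,w)K(\cdot,w)\big)}{\big(f,\,K(\cdot,w)\big)} .
\end{equation}

\subsection{Angular variables}

A change of variables removes the separate dependence on $A$ and $B$. We state it for a general $k$, as this is needed in the appendix. For $c>0$ and $x\in[0,1]$ put
\[
S(x)=\frac{\sin\phi x}{\sin\phi},\qquad g_c(x)=c^{-1}S(1-x)+cS(x),\qquad\gamma_c(x)=\frac{cS(x)}{g_c(x)} .
\]

\begin{lemma}\label{angles}
The map $\gamma_c$ is an increasing bijection of $[0,1]$. Under the substitution $y_i=\gamma_c(x_i)$,
\begin{equation}\label{measure}
\pi_\alpha(dy)=\Big(\frac\phi{\sin\phi}\Big)^{\alpha L-1}J(x)\prod_{i=1}^Ng_c(x_i)^{-2\alpha}\ \pi_\alpha(dx).
\end{equation}
Let $k$ be positive on $[0,1]^2$ and affine in each variable, with corner values $k_{ab}=k(a,b)$ satisfying
\begin{equation}\label{cross}
1-\omega=\frac{k_{01}k_{10}}{k_{00}k_{11}} .
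\end{equation}
If $cc'=\sqrt{k_{00}/k_{11}}$ and $c/c'=\sqrt{k_{01}/k_{10}}$, then
\begin{equation}\label{cosine}
k\big(\gamma_c(x),\gamma_{c'}(x')\big)=\sqrt{k_{00}k_{11}}\ \frac{\cos\phi(x-x')}{g_c(x)\,g_{c'}(x')} .
\end{equation}
\end{lemma}

\begin{proof}
The identity $S(x')S(1-x)-S(x)S(1-x')=S(x'-x)$ gives
\[
\gamma_c(x')-\gamma_c(x)=\frac{S(x'-x)}{g_c(x)g_c(x')},\qquad\gamma_c'(x)=\frac{\phi}{\sin\phi}\,g_c(x)^{-2}>0.
\]
Also $\gamma_c(0)=0$, $\gamma_c(1)=1$ and $g_c(0)g_c(1)=1$. This proves the first claim and \eqref{measure}.

Expand $k$ in the products of $y,1-y$ with $w,1-w$, and use $\sqrt{1-\omega}=\cos\phi$. The left side of \eqref{cosine}, multiplied by $g_c(x)g_{c'}(x')/\sqrt{k_{00}k_{11}}$, becomes
\[
S(1-x)S(1-x')+S(x)S(x')+\cos\phi\,\big[S(x)S(1-x')+S(1-x)S(x')\big].
\]
Let $\phi$ be real, and let $e_0,e_1$ be unit vectors in the plane at angles $0$ and $\phi$. Then $S(1-x)e_0+S(x)e_1$ is the unit vector at angle $\phi x$. The last display is the scalar product of two such vectors, so it equals $\cos\phi(x-x')$. The identity extends to imaginary $\phi$ by analyticity.
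\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
The function \eqref{k} satisfies \eqref{cross}, and it has $c=c'$. Insert \eqref{measure} and \eqref{cosine} into the eigenvalue equation for $\cK$. This shows that
\[
\sqrt{J(x)}\ f\big(\gamma_c(x_1),\dots,\gamma_c(x_N)\big)\prod_{i=1}^Ng_c(x_i)^{-\alpha}
\]
is a positive eigenfunction of $T$, hence a multiple of $\Psi$.

Choose $w_i=\gamma_c(\bar x_i)$ in \eqref{two}. The measure $f(y)K(y,w)\pi_\alpha(dy)$ becomes a multiple of $\Psi(x)T(x,\bar x)\pi_\alpha(dx)$. In \eqref{W} the factors $g_c$ cancel. With $\delta_i=x_i-\bar x_i$, so that $\delta_0=\delta_L=0$, we get
\[
W=-2\log\cos\frac\phi L+\sum_{i=1}^N\log\frac{\cos^2\phi\delta_i}{\cos(\phi\delta_i+\phi/L)\cos(\phi\delta_i-\phi/L)} .
\]
All the cosines are positive, because $|\delta_i\pm1/L|\le1$. The identity
\[
\cos(a+b)\cos(a-b)=\cos^2a\,\cos^2b\,(1-\tan^2a\tan^2b)
\]
now shows that $R$ is finite and that $W=-2L\log\cos(\phi/L)+R$. The two tangents are both real or both imaginary, so $R\ge0$. Hence \eqref{two} reads
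\begin{equation}\label{omegaonly}
\mu(A,B)=\mu_N\big(1-(1-A)(1-B)\big).
\end{equation}
Together with \eqref{FK} and \eqref{growth}, this proves (a).
\end{proof}

\subsection{Large deviations at fixed length}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
By \eqref{omegaonly} we may compute $\mu_N(\omega)$ with $(A,B)=(\omega,0)$. Then $\cK$ and $V$ are holomorphic in $\omega$ near each point of $(-\infty,1)$. The largest eigenvalue of $\cK$ is simple and isolated, so its Riesz projection $\Pi$ is holomorphic too. By \eqref{two}, $\mu_N=(\Pi1,V)/(\Pi1,1)$ is real analytic. At $\omega=0$ we have $K\equiv1$, and $V=\omega y_1+O(\omega^2)$. This gives $\mu_N'(0)=1/L$.

The potential \eqref{V} is convex in $(A,B)$. By H\"older's inequality and \eqref{growth}, so is $\mu(A,B)$. Taking $A=B=1-a$, we find that $a\mapsto\mu_N(1-a^2)$ is convex on $(0,\infty)$. Its derivative at $a\le1$ is therefore at most its derivative at $1$, which is $-2/L$. In other words,
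\begin{equation}\label{steep}
\mu_N'(\omega)\ge\frac1{L\sqrt{1-\omega}},\qquad0\le\omega<1 .
\end{equation}

At both ends of $\cD$ we have $\omega(\lambda)\to1$. The derivative $\omega'(\lambda)=A'(1-B)+B'(1-A)$ has a positive limit at the right end and a negative limit at the left end. The function $\lambda\mapsto\mu_N(\omega(\lambda))$ is analytic, and it is convex by (a). By \eqref{steep}, its derivative maps $\cD$ onto $\mathbb R$.

The large deviation principle now follows from the G\"artner--Ellis argument \cite[Section~2.3]{DZ}. Since every $j\in\mathbb R$ is a slope attained in $\cD$, both Chebyshev's inequality for the upper bound and the exponential tilt for the lower bound use only values $\lambda\in\cD$.
\end{proof}

\paragraph{The first two cumulants.}
For small $\omega$ we have $R=\theta^2L^{-2}\sum_i\delta_i^2+O(\theta^3)$. The variance of $x_i$ under $\pi_\alpha$ is $\bar x_i(1-\bar x_i)/(\alpha L+1)$. So \eqref{exact} gives, for every $N$,
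\[
\mu_N(\omega)=\frac\omega L+\frac{\alpha(2L^2+1)+3L}{6L^2(\alpha L+1)}\,\omega^2+O(\omega^3).
\]

\section{The limit of long chains}\label{sec:limit}

The first term of \eqref{exact} equals $\theta/L+O(L^{-3})$. To prove Theorem~\ref{main}(c), including the uniformity, it is therefore enough to show that
\begin{equation}\label{goal}
\alpha L^2\langle R\rangle\longrightarrow\tfrac18\cF(2\theta)
\end{equation}
whenever the left side is evaluated at parameters $\theta_L\to\theta<\pi^2/4$. We write $C_\theta$ to display the parameter in \eqref{CJ}. The main estimate is the following bound, which is derived in Appendix~\ref{app}.

\begin{lemma}\label{HS}
For every $\theta\in(0,\pi^2/4)$,
\[
\sup_{L\ge2}\iint C_\theta(x,x')^2\,\pi_\alpha(dx)\pi_\alpha(dx')<\infty .
\]
\end{lemma}

\subsection{Convergence to a Gaussian kernel}

Under $\pi_\alpha$ we may write $x_i=(\xi_1+\dots+\xi_i)/(\xi_1+\dots+\xi_L)$, with independent Gamma variables $\xi_i$ of shape $\alpha$. Let $\chi_L$ be the piecewise linear function with $\chi_L(i/L)=\sqrt{\alpha L}\,\delta_i$. By Donsker's theorem, $\chi_L$ converges in law to a standard Brownian bridge $\chi$. By Skorokhod's theorem, we can realise all these variables on one probability space $\Omega$ so that $\chi_L\to\chi$ uniformly, almost surely.

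We regard $T=T_L$ as a kernel on $\Omega\times\Omega$. Then $\Psi=\Psi_L$, viewed as a function on $\Omega$, is a positive normalised eigenfunction of $T_L$. So it is the Perron function in $L^2(\Omega)$.

We have
\begin{equation}\label{Jbound}
|\log J|\le\text{const}\cdot\sum_i\Delta_i^2\le\text{const}\cdot\max_i\Delta_i .
\end{equation}
Thus $J$ lies between two positive constants independent of $L$, and it tends to $1$ almost surely. Likewise $J(\bar x)\to1$. Let $\|\cdot\|$ be the norm of $L^2[0,1]$. Expanding the cosines and tangents gives, almost surely,
\begin{equation}\label{limits}
T_L(x,x')\to T_\infty(\chi,\chi'):=e^{\frac\theta2\|\chi-\chi'\|^2},\qquad
T_L(x,\bar x)\to e^{\frac\theta2\|\chi\|^2},\qquad
\alpha L^2R\to\theta^2\|\chi\|^2 .
\end{equation}

Next we check uniform integrability. Choose $\theta_*\in(0,\pi^2/4)$ with $\theta_L\le\theta_*$ for all $L$, and $p>1$ with $p\theta_*<\pi^2/4$. The Taylor coefficients of $-\log\cos$ are non-negative, and $C\le1$ for negative values of the parameter. Therefore
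\[
C_{\theta_L}^{\,p}\le C_{\theta_*}^{\,p}\le C_{p\theta_*}.
\]
By Lemma~\ref{HS}, the kernels $C_{\theta_*}$ and $T_L$ are bounded in $L^{2p}(\Omega\times\Omega)$.

The function $C_{\theta_*}(x,\cdot)^{2p}$ is convex, and $\bar x$ is the mean of $\pi_\alpha$. By Jensen's inequality, $C_{\theta_*}(\cdot,\bar x)$ is bounded in $L^{2p}(\Omega)$, and hence so is $T_L(\cdot,\bar x)$. Finally, for large $L$,
\[
0\le\alpha L^2R\le\text{const}\cdot\alpha\sum_i\delta_i^2,\qquad
\exp\Big(\theta_*\,\alpha\sum_i\delta_i^2\Big)\le C_{\theta_*}(x,\bar x)^2 .
\]
So every moment of $\alpha L^2R$ is bounded in $L$.

It follows that $T_L\to T_\infty$ in Hilbert--Schmidt norm, and that $T_L(\cdot,\bar x)$ and $\alpha L^2R\,T_L(\cdot,\bar x)$ converge in $L^2(\Omega)$. By Jentzsch's theorem the largest eigenvalue of $T_\infty$ is simple and isolated. Hence $\Psi_L$ converges in $L^2(\Omega)$ to the Perron function $\Psi_\infty$ of $T_\infty$. Passing to the limit in \eqref{R}, we obtain
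\begin{equation}\label{gauss}
\alpha L^2\langle R\rangle\longrightarrow\theta^2\,
\frac{\E\big[\|\chi\|^2\,\Psi_\infty\,e^{\theta\|\chi\|^2/2}\big]}{\E\big[\Psi_\infty\,e^{\theta\|\chi\|^2/2}\big]} .
\end{equation}

\subsection{The universal function}

The coefficients $\chi_k$ of $\chi$ in the basis $\sqrt2\sin\pi kt$ are independent centred Gaussians with variance $1/q_k$, where $q_k=\pi^2k^2$. Since $4\theta<\pi^2$, we can define
\[
r_k=\sqrt{q_k^2-4\theta q_k}>0,\qquad a_k=\frac{q_k-r_k}2,\qquad b_k=q_k-a_k-\theta=\frac{q_k-2\theta+r_k}2>0 .
\]
The numbers $a_k$ are bounded and have the sign of $\theta$. They satisfy
\begin{equation}\label{ab}
(a_k-\theta)\,b_k=\theta^2 .
\end{equation}
Because $q_k-2a_k=r_k>0$ and $\sum_k|a_k|/q_k<\infty$, the function $\exp\big(\frac12\sum_ka_k\chi_k^2\big)$ is in $L^2(\Omega)$. A Gaussian integration and \eqref{ab} give, for real $v$,
\[
\E\Big[e^{\frac\theta2(v-\chi_k)^2+\frac{a_k}2\chi_k^2}\Big]=\sqrt{\frac{q_k}{b_k}}\;e^{\frac12(\theta+\theta^2/b_k)v^2}=\sqrt{\frac{q_k}{b_k}}\;e^{\frac{a_k}2v^2}.
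\]
We multiply these identities over $k$. This is justified by monotone convergence if $\theta\ge0$ and by dominated convergence if $\theta<0$. The product $\prod_kq_k/b_k$ converges to a positive number. So $\exp\big(\frac12\sum_ka_k\chi_k^2\big)$ is a positive eigenfunction of $T_\infty$, and thus a multiple of $\Psi_\infty$.

Under the weight $\Psi_\infty e^{\theta\|\chi\|^2/2}$, the $\chi_k$ are therefore independent centred Gaussians with variance $1/b_k$. By \eqref{ab} and \eqref{F}, the limit in \eqref{gauss} is
\[
\sum_{k\ge1}\frac{\theta^2}{b_k}=\sum_{k\ge1}(a_k-\theta)=\frac12\sum_{k\ge1}\Big(\pi^2k^2-2\theta-\pi k\sqrt{\pi^2k^2-4\theta}\Big)=\frac18\cF(2\theta).
\]
This is \eqref{goal}, and the proof of Theorem~\ref{main} is complete. \qed

\subsection{Rate function and cumulants}

\begin{proof}[Proof of Corollary~\ref{cor}]
The function $\Lambda_0(\lambda)=\theta(\omega(\lambda))$ is the limit of the convex functions $L\mu_N(\omega(\lambda))$. It is analytic, and its derivative tends to $\pm\infty$ at the ends of $\cD$. So it is strictly convex, and $\lambda_j$ exists and is unique.

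Let $\lambda_{j,N}$ be the maximiser in $LI_N(j/L)=\sup_\lambda\{\lambda j-L\mu_N(\omega(\lambda))\}$. By concavity, $\lambda_{j,N}\to\lambda_j$. We insert \eqref{expansion}, which is uniform near $\lambda_j$. Evaluating at $\lambda_j$ gives the lower bound in \eqref{rate}. Evaluating at $\lambda_{j,N}$, and using $\lambda_{j,N}\,j-\Lambda_0(\lambda_{j,N})\le I(j)$, gives the upper bound.

For the cumulants, let $\theta$ be complex with $|\theta|\le1$. Then $|C_\theta|\le C_1$, and \eqref{Jbound} still holds. By Lemma~\ref{HS} and Jensen's inequality, $T_L$ and $T_L(\cdot,\bar x)$ are bounded uniformly in $L$ and $\theta$, in Hilbert--Schmidt norm and in $L^2$ respectively. Both are holomorphic in $\theta$. At $\theta=0$ they equal the projection on constants and the function $1$. By the Schwarz lemma they differ from these by $O(|\theta|)$, uniformly in $L$.

Hence there is a disc $|\theta|<\varepsilon$, independent of $L$, on which the Riesz projection $\Pi_L$ for the eigenvalue of $T_L$ near $1$ is holomorphic and satisfies $\Pi_L1=1+O(|\theta|)$. We replace $\Psi$ by $\Pi_L1$ in \eqref{R}. For small $\varepsilon$ the denominator stays close to $1$, and $|\alpha L^2R|\le\text{const}\cdot\alpha\sum_i\delta_i^2$. The moment bounds above then show that $\alpha L^2\langle R\rangle$ is holomorphic and uniformly bounded on the disc. By Vitali's theorem, the convergence \eqref{goal} extends to all derivatives at $0$.
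\end{proof}

\section{Conclusion and outlook}

We have extended the duality of the open non-compact chain to the current. The twisted Hamiltonian then becomes a reversible generator plus a potential, and its ground state is the Perron function of an explicit kernel. This gave the large deviation principle at every length, the additivity principle, and the universal correction.

Some questions remain. The representation \eqref{exact} is not a closed formula, since it involves $\Psi$; a Baxter equation might make it explicit. Theorem~\ref{main}(c) does not cover regimes in which $\omega\to1$ or $\omega\to-\infty$ together with $N$. The first of these corresponds to currents much larger than $1/L$, and there the lowest mode of the Gaussian kernel becomes critical. Finally, Lemma~\ref{commute} relies on the identity \eqref{log}, which is special to the harmonic rates. The same problem for the original KMP model is therefore left open.

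\appendix

\section{Derivation of Lemma \ref{HS}}\label{app}

Let $n=\alpha L$ and $\kappa(\omega)=\phi/\sin\phi$. Define
\[
\Phi(\omega)=\iint\prod_{i=1}^N\big(1-\omega y_i(1-w_i)\big)^{-2\alpha}\,\pi_\alpha(dy)\pi_\alpha(dw).
\]
This function is holomorphic on $\mathbb C\setminus[1,\infty)$, and it is positive and increasing on $(-\infty,1)$. For every $k$ as in Lemma~\ref{angles},
\begin{equation}\label{Phi}
\iint\prod_{i=1}^N\Big(\frac{k_{00}k_{11}}{k(y_i,w_i)^2}\Big)^{\alpha}\pi_\alpha(dy)\pi_\alpha(dw)
=\kappa(\omega)^{2n-2}\,\|T\|_{\rm HS}^2=\Phi(\omega).
\end{equation}
The first equality follows from \eqref{measure} and \eqref{cosine}. The second is the special case $k=1-\omega y(1-w)$.

\subsection{An Abel transform}

Let $\zeta$ have the Beta$(n,\frac12)$ distribution. We claim that, for all $\omega<1$,
\begin{equation}\label{abel}
\E\,\Phi(\zeta\omega)=\kappa(\omega)^{2n-1}\int\prod_{i=0}^N\Big(\frac{\sin\phi\Delta_i}{\phi\Delta_i}\Big)^{2\alpha-1}\pi_{2\alpha}(dx).
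\end{equation}
Both sides are real analytic, so it suffices to treat $\omega=-\sinh^2\psi$ with $\psi>0$. Below, $\propto$ means equality up to a factor depending only on $\alpha$ and $L$.

For points $P=(u,v)$ with $u+v>0$, write $P\prec P'$ if $u<u'$ and $v<v'$. Set
\[
\eta(P,P')=\frac{(u'-u)(v'-v)}{(u+v)(u'+v')},\qquad
G(P_0,P_L)=\int_{P_0\prec P_1\prec\dots\prec P_L}\ \prod_{i=0}^N\eta(P_i,P_{i+1})^{\alpha-1}\prod_{i=1}^N\frac{du_i\,dv_i}{(u_i+v_i)^2}.
\]
Substitute $u_i=u_0+(u_L-u_0)y_i$ and $v_i=v_0+(v_L-v_0)w_i$. Then $u_i+v_i=k(y_i,w_i)$ for a positive affine function $k$, which satisfies $k_{01}k_{10}/(k_{00}k_{11})=1+\eta(P_0,P_L)$. Collecting the powers and using \eqref{Phi}, we find
\begin{equation}\label{Gform}
G(P_0,P_L)\propto\eta(P_0,P_L)^{n-1}\,\Phi\big(-\eta(P_0,P_L)\big).
\end{equation}

Now use the coordinates $u+v=e^{2\tau}$ and $u-v=\xi$, so that $du\,dv/(u+v)^2=e^{-2\tau}d\tau\,d\xi$. For $\tau<\tau'$ define $t$ by
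\[
\xi'-\xi=2t\,e^{\tau+\tau'}\sinh(\tau'-\tau).
\]
Then $P\prec P'$ is equivalent to $\tau<\tau'$ and $|t|<1$, and we have $\eta(P,P')=(1-t^2)\sinh^2(\tau'-\tau)$.

Fix $P_0$ with $\tau_0=0$, fix $\tau_L=\psi$, and integrate $G$ over $\xi_L$. On one hand, \eqref{Gform} gives
\[
\int G\,d\xi_L\propto e^\psi\sinh^{2n-1}\!\psi\int_{-1}^1(1-t^2)^{n-1}\,\Phi\big((1-t^2)\omega\big)\,dt
\ \propto\ e^\psi\sinh^{2n-1}\!\psi\ \,\E\,\Phi(\zeta\omega).
\]
On the other hand, in the definition of $G$ we may replace $\xi_1,\dots,\xi_L$ by the variables $t$ of the $L$ consecutive pairs. The Jacobian is $2^Le^\psi\prod_{i=1}^Ne^{2\tau_i}\prod_{i=0}^N\sinh(\tau_{i+1}-\tau_i)$. The integrals over the $t$ variables factorise, and so
\[
\int G\,d\xi_L\propto e^\psi\int_{0<\tau_1<\dots<\tau_N<\psi}\ \prod_{i=0}^N\sinh^{2\alpha-1}(\tau_{i+1}-\tau_i)\ d\tau_1\cdots d\tau_N .
\]
Setting $\tau_i=\psi x_i$ and comparing the two expressions gives \eqref{abel} up to a constant factor. The factor is $1$, since both sides of \eqref{abel} tend to $1$ as $\psi\to0$.

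\subsection{The uniform bound}

Fix $\omega\in(0,1)$. Constants may now depend on $\omega$ and $\alpha$, but not on $L$. For large $L$ we have $n>1$, and $\omega'=\omega/(1-1/n)$ is at most $(1+\omega)/2$.

Since $\E(1-\zeta)=1/(2n+1)$, Markov's inequality shows that $\zeta\omega'\ge\omega$ with probability at least $\frac12$. As in \eqref{Jbound}, the product in \eqref{abel} is bounded by a constant at the parameter $\omega'$. Because $\Phi$ is positive and increasing,
\[
\Phi(\omega)\le2\,\E\,\Phi(\zeta\omega')\le\text{const}\cdot\kappa(\omega')^{2n-1}\le\text{const}\cdot\kappa(\omega)^{2n-2}.
\]
The last step uses $\omega'-\omega=O(1/n)$ and the fact that $\log\kappa$ is Lipschitz on $[0,(1+\omega)/2]$.

By \eqref{Phi}, $\|T\|_{\rm HS}$ is thus bounded for large $L$. It is finite for each of the remaining values of $L$. Since $J$ is bounded below by \eqref{Jbound}, Lemma~\ref{HS} follows. \qed

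{\small
\begin{thebibliography}{99}

\bibitem{BD} T.~Bodineau and B.~Derrida, ``Current fluctuations in nonequilibrium diffusive systems: an additivity principle,'' \emph{Phys. Rev. Lett.} {\bf 92} (2004) 180601.

\bibitem{DDR} B.~Derrida, B.~Dou\c{c}ot and P.-E.~Roche, ``Current fluctuations in the one-dimensional symmetric exclusion process with open boundaries,'' \emph{J. Stat. Phys.} {\bf 115} (2004) 717--748.

\bibitem{ILW} A.~Imparato, V.~Lecomte and F.~van Wijland, ``Equilibrium-like fluctuations in some boundary-driven open diffusive systems,'' \emph{Phys. Rev. E} {\bf 80} (2009) 011131, arXiv:0904.1478.

\bibitem{ADLW} C.~Appert-Rolland, B.~Derrida, V.~Lecomte and F.~van Wijland, ``Universal cumulants of the current in diffusive systems on a ring,'' \emph{Phys. Rev. E} {\bf 78} (2008) 021122.

\bibitem{KMP} C.~Kipnis, C.~Marchioro and E.~Presutti, ``Heat flow in an exactly solvable model,'' \emph{J. Stat. Phys.} {\bf 27} (1982) 65--74.

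\bibitem{BDGJL} L.~Bertini, A.~De Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim, ``Non equilibrium current fluctuations in stochastic lattice gases,'' \emph{J. Stat. Phys.} {\bf 123} (2006) 237--276.

\bibitem{HG} P.~I.~Hurtado and P.~L.~Garrido, ``Test of the additivity principle for current fluctuations in a model of heat conduction,'' \emph{Phys. Rev. Lett.} {\bf 102} (2009) 250601, arXiv:0809.3966.

\bibitem{CFFGR} G.~Carinci, C.~Franceschini, R.~Frassek, C.~Giardin\`a and F.~Redig, ``Large deviations and additivity principle for the open harmonic process,'' \emph{Commun. Math. Phys.} {\bf 406} (2025) 103, arXiv:2307.14975.

\bibitem{GS1} C.~Giardin\`a and T.~Sasamoto, ``Large spin large deviations for interacting particle systems,'' arXiv:2610.33523.

\bibitem{FGK} R.~Frassek, C.~Giardin\`a and J.~Kurchan, ``Non-compact quantum spin chains as integrable stochastic particle processes,'' \emph{J. Stat. Phys.} {\bf 180} (2020) 135--171, arXiv:1904.01048.

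\bibitem{FFG} C.~Franceschini, R.~Frassek and C.~Giardin\`a, ``Integrable heat conduction model,'' \emph{J. Math. Phys.} {\bf 64} (2023) 043304.

\bibitem{FG} R.~Frassek and C.~Giardin\`a, ``Exact solution of an integrable non-equilibrium particle system,'' \emph{J. Math. Phys.} {\bf 63} (2022) 103301, arXiv:2107.01720.

\bibitem{CFGGT} G.~Carinci, C.~Franceschini, D.~Gabrielli, C.~Giardin\`a and D.~Tsagkarogiannis, ``Solvable stationary non equilibrium states,'' \emph{J. Stat. Phys.} {\bf 191} (2024) 10.

\bibitem{RvT} F.~Redig and B.~van Tol, ``Ergodic properties of the harmonic process,'' arXiv:2604.17469.

\bibitem{GRvT} C.~Giardin\`a, F.~Redig and B.~van Tol, ``Intertwining and propagation of mixtures for generalized KMP models and harmonic models,'' arXiv:2406.01160.

\bibitem{CFG} F.~Casini, R.~Frassek and C.~Giardin\`a, ``The boundary-driven multispecies harmonic process,'' arXiv:2607.26262.

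\bibitem{GS2} C.~Giardin\`a and T.~Sasamoto, ``Path space large deviation on a lattice for interacting particle systems,'' arXiv:2610.33524.

\bibitem{GLMV} M.~Gorissen, A.~Lazarescu, K.~Mallick and C.~Vanderzande, ``Exact current statistics of the asymmetric simple exclusion process with open boundaries,'' \emph{Phys. Rev. Lett.} {\bf 109} (2012) 170601.

\bibitem{BC} G.~Barraquand and I.~Corwin, ``Random-walk in Beta-distributed random environment,'' \emph{Probab. Theory Relat. Fields} {\bf 167} (2017) 1057--1116.

\bibitem{LIW} V.~Lecomte, A.~Imparato and F.~van Wijland, ``Current fluctuations in systems with diffusive dynamics, in and out of equilibrium,'' \emph{Prog. Theor. Phys. Suppl.} {\bf 184} (2010) 276, arXiv:0911.0564.

\bibitem{PG} V.~Pasquier and M.~Gaudin, ``The periodic Toda chain and a matrix generalization of the Bessel function recursion relations,'' \emph{J. Phys. A} {\bf 25} (1992) 5243.

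\bibitem{DKM} S.~E.~Derkachov, G.~P.~Korchemsky and A.~N.~Manashov, ``Baxter Q-operator and separation of variables for the open $SL(2,\mathbb R)$ spin chain,'' \emph{JHEP} {\bf 10} (2003) 053, arXiv:hep-th/0309144.

\bibitem{FV} J.~Faraut and G.~A.~Viano, ``Volterra algebra and the Bethe--Salpeter equation,'' \emph{J. Math. Phys.} {\bf 27} (1986) 840.

\bibitem{DZ} A.~Dembo and O.~Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

\end{thebibliography}}

\end{document}
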